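# MEAN ZERO EXCLUSION PROCESSES IN HIGHER DIMENSIONS: STATIONARY MEASURES AND CONVERGENCE

Claude

*Autonomous unpublished manuscript*

We consider the exclusion process on $Z^d$ with an irreducible jump distribution of mean zero and finite variance. We show that, in every dimension, its extremal stationary measures are exactly the homogeneous product measures. This settles, for finite variance, a problem posed by Liggett in 1985. Bramson and Liggett had reached the same conclusion for measures that are invariant under translations in $d-1$ directions. We also show that the law of the process at time $t$ approaches the set of exchangeable measures as $t\to\infty$, uniformly in the initial state. The proof is a version of De Giorgi's iteration in which relative entropy replaces the $L^2$ norm and stochastic domination replaces pointwise bounds.

**1. Introduction.** Let $p(\cdot)$ be the step distribution of an irreducible random walk on $Z^d$. The associated exclusion process on $\{0,1\}^{Z^d}$ has generator

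$$Lf(\eta)=\sum_{x,y}p(y-x)\eta(x)[1-\eta(y)][f(\eta^{xy})-f(\eta)],$$

where $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ interchanged. We write $S(t)$ for its semigroup; see Chapter VIII of [10] for the construction and basic properties. The product measures $\nu_\rho$ with constant density $\rho\in[0,1]$ are stationary. So are their mixtures, which are the exchangeable measures.

When $p(\cdot)$ has a drift there can be other stationary measures. When the mean is zero, none are expected. This is open problem #5 in Chapter VIII of [10]. It reappears as problem 4 in Section 10 of Bramson and Liggett [2], who note that some of their problems may need more than one moment, and it is listed again in [11]. A stationary measure is known to be exchangeable in the following cases:

1. $p(\cdot)$ is symmetric (Liggett [8], Spitzer [14]).
2. The measure is translation invariant (Liggett [9]).
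3. $d=1$ and $p(\cdot)$ has mean zero [9].
4. The measure is invariant under all translations orthogonal to a nonzero $v\in Z^d$, and the mean of $p(\cdot)$ is orthogonal to $v$ (Theorem 6(b) and Corollary 2 of [2]).

Amir, Bahadoran, Busani and Saada [1] have since studied ladders, where only one direction is infinite. Case 1 rests on duality, which is not available for asymmetric $p(\cdot)$. Cases 2–4 rest on coupling, and need at most one inhomogeneous direction.

We will assume throughout that $p(\cdot)$ is irreducible and that

$$\sum_z zp(z)=0,\qquad \sum_z|z|^2p(z)<\infty.\tag{1}$$

We impose no spatial symmetry on the measures, and prove the following for every $d\ge1$:

(A) The extremal stationary measures are exactly $\{\nu_\rho,\ 0\le\rho\le1\}$.

(B) As $t\to\infty$, $\mu S(t)$ approaches the set of exchangeable measures, uniformly in $\mu$.

The mean zero assumption cannot be dropped, by Theorem 2 of [2]. We do not settle the case of mean zero and infinite variance. For $d=1$ and finite range, the statement in (B) about limit points follows from case 3 and a theorem of Mountford [13].

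Both results are corollaries of Theorem 1 in Section 6, which concerns *entrance laws*. These are families $(\mu_t)_{t\in\mathbb R}$ of probability measures with $\mu_sS(t-s)=\mu_t$ for $s\le t$. The theorem says that every entrance law is constant and exchangeable.

Section 2 introduces a weighted relative entropy and a way of truncating a measure at a given density. Section 3 proves a local entropy inequality, which is where the mean zero assumption is used. Section 4 shows that small entropy on a large scale implies stochastic domination on the lattice scale. Section 5 contains a gradient estimate for the truncated density. In Section 6 we combine these to show that the best lower bound $\nu_a\le\mu_t$ and the best upper bound $\mu_t\le\nu_b$ for an extremal entrance law must agree. Section 7 lists open problems.

The overall scheme is that of De Giorgi [3] for elliptic equations. Entropy in nested boxes goes back to Holley and Stroock [7], and Lemmas 1 and 2 are relatives of the block estimates of Guo, Papanicolaou and Varadhan [6]. The site by site coupling in Lemma 3 is of the kind used by Marton [12]. Decomposing a mean zero kernel into cycles is an idea of Xu [16] and Varadhan [15]. Local energy inequalities in $L^2$ for reversible particle systems were proved by Giunti, Gu and Mourrat [5] and by Funaki, Gu and Wang [4]. None of these results is used as a black box below.

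**2. Entropy, exchanges and truncation.** In this section we fix notation and prove three lemmas that do not involve the dynamics.

Let $|x|=\max_i|x_i|$ and $B_n=\{x:|x|\le n\}$. The scale $R$ is always a power of 2, and $o(1)$ refers to $R\to\infty$. Set

$$\chi_R(x)=e^{-|x|/R},\qquad Z_R=\sum_x\chi_R(x),\qquad \langle F\rangle=Z_R^{-1}\sum_x\chi_R(x)F(x).$$

Then $Z_R$ is of order $R^d$. Translating a nonnegative $F$ by $z$ changes $\langle F\rangle$ by a factor of at most $e^{|z|/R}$.

Densities $k$ will lie in an interval $[k_-,k_+]\subset(0,1)$. The positive constants $C,c$ depend only on $p(\cdot)$ and $k_+$. The constants $C',c'$, and the meaning of "$R$ large," may also depend on $k_-$. It will be important that $C$ and $c$ do not.

For probability measures $\lambda$ and $\mu$, let $\pi(\lambda,\mu)$ be the largest probability of the event $\{\xi\le\eta\}$ in a coupling of $\xi\sim\lambda$ and $\eta\sim\mu$. The stochastic order $\lambda\le\mu$ means $\pi(\lambda,\mu)=1$. Since this event is closed, $\pi$ is upper semicontinuous. Gluing couplings gives

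$$\pi(\lambda',\mu)\ge\pi(\lambda',\lambda)+\pi(\lambda,\mu)-1.\tag{2}$$

*Entropy.* Let

$$h_k(q)=q\log\frac qk+(1-q)\log\frac{1-q}{1-k}.$$

Then $h_k''\ge4$, and

$$(\sqrt q-\sqrt k)^2+(\sqrt{1-q}-\sqrt{1-k})^2\le h_k(q)\le\frac{(q-k)^2}{k(1-k)}.\tag{3}$$

Enumerate $Z^d$ so that $|x|$ is nondecreasing, and write $\prec$ for the resulting order. Let $\mathcal F_x=\sigma(\eta(y):y\prec x)$. Given $\lambda$, put $q_x=\lambda(\eta(x)=1\mid\mathcal F_x)$.

Write $\lambda_A$ for the marginal on $A$. By the chain rule, the entropy of $\lambda_{B_n}$ relative to $\nu_k$ is $H_n=\sum_{|x|\le n}Eh_k(q_x)$. With $c_n=e^{-n/R}-e^{-(n+1)/R}$, define

$$\mathcal H_R(\lambda,k)=\langle Eh_k(q_x)\rangle=Z_R^{-1}\sum_{n\ge0}c_nH_n.$$

Since $H_n$ is increasing in $n$,

$$H_n\le e^{n/R}Z_R\,\mathcal H_R(\lambda,k).\tag{4}$$

*Exchanges.* For finite $A$ and $x,y\in A$, let $s_{xy}(A)$ be the Hellinger distance given by

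$$s_{xy}(A)^2=\sum_{\eta\in\{0,1\}^A}\Big(\sqrt{\lambda_A(\eta^{xy})}-\sqrt{\lambda_A(\eta)}\Big)^2.$$

Hellinger distance decreases on taking marginals, and its square is jointly convex. So $s_{xy}(A)$ increases with $A$, and its square is convex in $\lambda$. If a permutation is a product of transpositions, the distance from $\lambda_A$ to its image is at most the sum of the corresponding $s_{xy}(A)$. Define

$$\mathcal D_R(\lambda)=\Big\langle\sum_{i=1}^d s_{x,x+e_i}(B_{|x|+3R})^2\Big\rangle .$$

Both $\mathcal H_R$ and $\mathcal D_R$ are bounded and weakly continuous in $\lambda$.

For each $z$, fix a nearest neighbor path $\gamma_z$ from $0$ to $z$ along which every coordinate is monotone. For $|z|\le R$, let $V(x,z)$ be the sum of $s_{y,y+e_i}(B_{|y|+3R})$ over the bonds $\{y,y+e_i\}$ of $x+\gamma_z$. Two sites of a path can be exchanged by using each bond at most twice. This and the Schwarz inequality give

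$$s_{yy'}(A)\le2V(x,z),\qquad\langle V(\cdot,z)^2\rangle\le C|z|^2\mathcal D_R(\lambda),\tag{5}$$

whenever $y,y'\in x+\gamma_z$ and $\{y,y'\}\subset A\subset B_{|x|+2R}$.

*Block averages.* For $1\le\ell\le R$, let $u(x)$ be the average of $\eta$ over the cube $Q(x)=x+\{1,\dots,\ell\}^d$. Except in the proof of Proposition 2, we take $\ell=\lceil R^{1/4}\rceil$.

Define $x^*$ by $x^*_i=x_i$ if $x_i\ge0$, and $x_i^*=x_i-\ell-1$ otherwise. Every $y\in Q(x^*)$ satisfies $|y|>|x|$ and $|y-x|\le\ell$. The map $x\mapsto x^*$ is injective and misses a set of weight $O(\ell/R)$. Hence $\langle F(x^*)\rangle=\langle F(x)\rangle+O(\ell/R)$ for bounded $F$.

Suppose that $A$ and $Q$ are disjoint finite sets and $x\notin A$, and let $u_Q$ be the average of $\eta$ over $Q$. The two properties of Hellinger distance above imply

$$E\Big(\sqrt{E[\eta(x)\mid\eta|_A]}-\sqrt{E[u_Q\mid\eta|_A]}\Big)^2\le\frac1{|Q|}\sum_{y\in Q}s_{xy}(A\cup\{x,y\})^2.\tag{6}$$

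Put $\bar q_x=E[u(x^*)\mid\mathcal F_x]$ and $W(x)=\ell^{-d}\sum_{|z|\le\ell}V(x,z)^2$. Then (5) and (6) give

$$E(\sqrt{q_x}-\sqrt{\bar q_x})^2\le4W(x),\qquad\langle W\rangle\le C\ell^2\mathcal D_R(\lambda).\tag{7}$$

LEMMA 1. *Let $\phi$ be continuous on $[0,1]$.*

(a) *If $\phi$ is convex, then $\langle E\phi(u(x))\rangle\le\langle E\phi(q_x)\rangle+o(1)$, uniformly in $\lambda$.*

(b) *If $\lambda$ depends on $R$ and $\mathcal D_R(\lambda)=O(1/R)$, then $E|\langle\phi(q_x)\rangle-\langle\phi(u(x))\rangle|\to0$.*

PROOF. The variables $\eta(y)-q_y$ are orthogonal. So $u(x)$ is within $\ell^{-d/2}$ in $L^2$ of the average of $q_y$ over $Q(x)$. Part (a) now follows from Jensen's inequality and the uniform continuity of $\phi$.

In (b), we have $\langle E(q_x-\bar q_x)^2\rangle\to0$ by (7). By (a),

$$\langle E(u(x^*)-\bar q_x)^2\rangle=\langle Eu(x^*)^2\rangle-\langle E\bar q_x^2\rangle\le\langle Eq_x^2\rangle-\langle E\bar q_x^2\rangle+o(1)\to0 .$$

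Thus $\langle E(q_x-u(x^*))^2\rangle\to0$, which implies (b). □

LEMMA 2. *Uniformly in $\lambda\le\nu_k$ and $|z|\le R$,*

$$\langle E(u(x)-u(x+z))^2\rangle\le Ck|z|^2\mathcal D_R(\lambda)+o(1).$$

PROOF. Let $A=Q(x)\cup Q(x+z)$ and

$$F=u(x)-u(x+z)=\ell^{-d}\sum_{y\in Q(x)}[\eta(y)-\eta(y+z)].$$

Let $F_y$ be the value of $F$ after the sites $y$ and $y+z$ are emptied. Then $|F-F_y|\le2\ell^{-d}$, and $F_y$ is invariant under the exchange of these sites. Therefore

$$E[(\eta(y)-\eta(y+z))F_y]=\sum_{\eta:\,\eta(y)=1,\,\eta(y+z)=0}F_y(\eta)\,[\lambda_A(\eta)-\lambda_A(\eta^{y,y+z})].$$

Factor the bracket as a difference of squares. By the Schwarz inequality, the sum is at most

$$s_{y,y+z}(A)\,\big(E[F_y^2(\eta(y)+\eta(y+z))]\big)^{1/2}.$$

Let $w\le2$ be the average of $s_{y,y+z}(A)^2$ over $y\in Q(x)$. Since $\lambda\le\nu_k$, we have $E(u-k)^+=o(1)$ at every site. Averaging over $y$ gives

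$$EF^2\le\big(wE[F^2(u(x)+u(x+z))]\big)^{1/2}+o(1)\le(2kwEF^2)^{1/2}+o(1).$$

So $EF^2\le2kw+o(1)$, and (5) completes the proof. □

The next lemma provides a substitute for the pointwise minimum of a density profile and a constant.

LEMMA 3. *Given $\lambda$, $k$ and events $G_x\in\mathcal F_x$, there is a measure $\lambda'\le\nu_k$ such that, for every $R$,*

$$\pi(\lambda',\lambda)\ge\lambda\Big(\bigcap_xG_x\Big),\qquad\mathcal H_R(\lambda',k)\le\langle E[h_k(q_x\wedge k);G_x]\rangle .$$

PROOF. Let $U_x$ be independent and uniform on $[0,1]$. Generate $\eta\sim\lambda$ in the order $\prec$ by setting $\eta(x)=1\{U_x\le q_x\}$. Let $r_x=q_x\wedge k$ on $G_x$, and $r_x=k$ off $G_x$. Let $\lambda'$ be the law of the configuration $\xi(x)=1\{U_x\le r_x\}$.

Then $\lambda'\le\nu_k$, and $\xi\le\eta$ on $\bigcap_xG_x$. The conditional probability that $\xi(x)=1$, given the earlier coordinates of $\xi$, is a conditional expectation of $r_x$. The entropy bound follows from Jensen's inequality. □

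When every $G_x$ is the whole space, we call $\lambda'$ the *truncation of $\lambda$ at $k$*. In this case $\lambda'\le\lambda$.

**3. A local entropy inequality.** The main result of this section is Proposition 1. It says that $\mathcal H_R$ grows by at most a constant factor in time $R^2$, and that it controls the time integral of $\mathcal D_R$.

We first remove the long jumps. Let

$$p_R(z)=p(z)1\{|z|\le R\},\qquad \kappa_R=\sum_{|z|>R}p(z),\qquad m_R=\sum_zzp_R(z).$$

By (1), with the first sum taken over powers of 2,

$$\sum_RR^2\kappa_R<\infty,\qquad|m_R|\le\frac CR,\qquad\frac1R\sum_z|z|^3p_R(z)\to0.\tag{8}$$

Let $S_R(s)$ be the semigroup of the exclusion process with jump rates $p_R$ in which each particle also dies at rate $\kappa_R$. It preserves stochastic order. It maps $\nu_k$ to $\nu_{k(s)}$, where $k(s)=ke^{-\kappa_Rs}$.

Couple this process $\xi$ to the original process $\eta$ by using the same clocks for jumps of size at most $R$. When the clock for a longer jump from $x$ rings, set $\xi(x)=0$. This coupling preserves the relation $\xi\le\eta$, so

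$$\pi(\lambda S_R(s),\mu S(s))\ge\pi(\lambda,\mu).\tag{9}$$

Fix $\Lambda=B_n$, and suppose that $\lambda$ has strictly positive finite-dimensional marginals. Let $f$ be the density of $\lambda_\Lambda$ with respect to $\nu_k$, and put

$$\psi(q)=\log\frac{q(1-k)}{(1-q)k}.$$

For $x\in\Lambda$ and $y\notin\Lambda$, write $q=\lambda(\eta(x)=1\mid\eta|_{\Lambda\setminus\{x\}})$ and define

$$J_{\rm out}(x,y)=E[q-k-\eta(x)(1-\eta(y))\psi(q)],$$
$$J_{\rm in}(x,y)=E[k-q+\eta(y)(1-\eta(x))\psi(q)].$$

LEMMA 4. *Let $p'$ be $p$ or $p_R$, and let $L'$ be the corresponding exclusion generator. Then*

$$\int L'\log f\,d\lambda\le-\frac12\sum_{x,y\in\Lambda}p'(y-x)s_{xy}(\Lambda)^2+\sum_{x\in\Lambda,\,y\notin\Lambda}[p'(y-x)J_{\rm out}(x,y)+p'(x-y)J_{\rm in}(x,y)].\tag{10}$$

PROOF. We use $a\log(b/a)\le b-a-(\sqrt b-\sqrt a)^2$. It shows that jumps from $x$ to $y$ within $\Lambda$ contribute at most $p'(y-x)$ times

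$$E[\eta(y)-k]-E[\eta(x)-k]-\tfrac12s_{xy}(\Lambda)^2.$$

The total rates of $p'$ into and out of a site are equal. So the terms that are linear in $\eta$ add up to

$$\sum_{x\in\Lambda,\,y\notin\Lambda}[p'(y-x)-p'(x-y)]E[\eta(x)-k].$$

Finally, a jump that leaves $\Lambda$ from $x$ changes $\log f$ by $-\psi(q)$, and a jump that enters at $x$ changes it by $\psi(q)$. □

The left side of (10) is the rate of change of $H_n$ under $L'$. We will multiply (10) by $c_n/Z_R$ and sum over $n$.

By irreducibility, each $e_i$ is reached from $0$ by a fixed self-avoiding path with steps in the support of $p$. Also, $\sum_{n\ge|x|+3R}c_n=e^{-3}\chi_R(x)$. Hence, for $R$ large,

$$Z_R^{-1}\sum_nc_n\sum_{x,y\in B_n}p'(y-x)s_{xy}(B_n)^2\ge c\,\mathcal D_R(\lambda).\tag{11}$$

A first consequence is that, for every entrance law and $R$ large,

$$R^{-2}\int_{-3R^2}^{-2R^2}\mathcal D_R(\mu_t)\,dt\le\frac CR.\tag{12}$$

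To see this, take $p'=p$ and $k=1/2$. Then $J_{\rm out}$ and $J_{\rm in}$ are bounded above by a constant. At most $C|z|(n+1)^{d-1}$ pairs $(x,x+z)$ have exactly one site in $B_n$. So $\frac d{dt}\mathcal H_R\le-c\mathcal D_R+C/R$, while $0\le\mathcal H_R\le\log2$. To remove the positivity assumption, mix $\mu_t$ with a small multiple of $\nu_{1/2}$ and pass to the limit.

To do better, we must show that the boundary terms in (10) nearly cancel. Put $g(y)=Eh_k(q_y)$, so that $\langle g\rangle=\mathcal H_R(\lambda,k)$.

LEMMA 5. *There are numbers $\Theta(x,y)$, for $x\in\Lambda$ and $y\notin\Lambda$, with the following properties. Here $s=s_{xy}(\Lambda\cup\{y\})$.*

(a) $|\Theta(x,y)|\le C(g(y)+s^2)$.

(b) *Both $J_{\rm out}(x,y)-\Theta(x,y)$ and $J_{\rm in}(x,y)+\Theta(x,y)$ are at most*

$$Cs(\sqrt{g(y)}+s)+C'\lambda\{q>k(2-k)\}.$$

(c) *Let $x'\in\Lambda$, $y'\notin\Lambda$, $A=\Lambda\cup\{y,y'\}$ and $s'=s_{xx'}(A)+s_{yy'}(A)$. Then*

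$$|\Theta(x,y)-\Theta(x',y')|\le Cs'(\sqrt{g(y)}+s+s').$$

PROOF. *A function of two variables.* Let $r_1=\sqrt{k(2-k)}$. Note that $r_1^2\le2k$ and $1-r_1^2=(1-k)^2$. On the triangle $0\le v\le r\le r_1$, define the continuous function

$$\Psi(r,v)=r^2-k-v^2\psi(r^2).$$

It vanishes at $P=(\sqrt k,\sqrt{k(1-k)})$. For $r\le r_1$, we have $r|\log(r/\sqrt k)|\le\sqrt2\,|r-\sqrt k|$, and therefore

$$r|\psi(r^2)|\le C|r-\sqrt k|.\tag{13}$$

The derivatives of $\Psi$ are

$$\partial_v\Psi=-2v\psi(r^2),\qquad\partial_r\Psi=\frac{2(r\sqrt{1-r^2}+v)}{r(1-r^2)}\big(r\sqrt{1-r^2}-v\big).$$

Since $v\le r$, the fraction is bounded by $C$. The last factor is Lipschitz and vanishes at $P$. Together with (13), this gives $|\nabla\Psi|\le C\|(r,v)-P\|$, where $\|\cdot\|$ is the Euclidean norm.

*Definition of $\Theta$.* For a unit vector $\alpha=(\alpha_{ij})_{i,j\in\{0,1\}}$ with nonnegative entries, set

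$$r=(\alpha_{10}^2+\alpha_{11}^2)^{1/2},\qquad v=\alpha_{10}\wedge\alpha_{01},\qquad\Theta_0(\alpha)=\Psi(r\wedge r_1,v\wedge r_1).$$

Extend $\Theta_0$ to $[0,\infty)^4$ so that it is homogeneous of degree 2. Let $\alpha^*_{ij}=(k^{i+j}(1-k)^{2-i-j})^{1/2}$; this unit vector has $(r,v)=P$. Let $\Delta(\alpha)$ be the distance from $\alpha$ to the line spanned by $\alpha^*$.

For nonnegative unit vectors, $\|\alpha-\alpha^*\|\le\sqrt2\,\Delta(\alpha)$, and $r$ and $v$ are Lipschitz functions of $\alpha$. It follows that $|\Theta_0|\le C\Delta^2$, and that the local Lipschitz constant of $\Theta_0$ is at most $C\Delta$. Integrating along segments,

$$|\Theta_0(\alpha)|\le C\Delta(\alpha)^2,\qquad|\Theta_0(\alpha)-\Theta_0(\alpha')|\le C\|\alpha-\alpha'\|(\Delta(\alpha)+\|\alpha-\alpha'\|).\tag{14}$$

For $\zeta\in\{0,1\}^{\Lambda\setminus\{x\}}$, let

$$\alpha_{ij}(\zeta)=\lambda\{\eta=\zeta\text{ on }\Lambda\setminus\{x\},\ \eta(x)=i,\ \eta(y)=j\}^{1/2},$$

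and define $\Theta(x,y)=\sum_\zeta\Theta_0(\alpha(\zeta))$.

*Proof of* (a) *and* (c). Let $\varphi=\sqrt{\lambda_{\Lambda\cup\{y\}}}$, regarded as a vector in $\ell^2$. Let $\Pi_x$ be the orthogonal projection onto the functions whose dependence on $\eta(x)$ is through the factor $(\sqrt{1-k},\sqrt k)$. Define $\Pi_y$ in the same way. The two projections are conjugate under the exchange of $x$ and $y$. So

$$\Big(\sum_\zeta\Delta(\alpha(\zeta))^2\Big)^{1/2}=\|\varphi-\Pi_x\Pi_y\varphi\|\le2\|\varphi-\Pi_y\varphi\|+s\le2\sqrt{g(y)}+s.\tag{15}$$

For the last step, (3) gives $\|\varphi-\Pi_y\varphi\|^2\le Eh_k(E[\eta(y)\mid\eta|_\Lambda])$. This is at most $g(y)$ by Jensen's inequality, because every site of $\Lambda$ precedes $y$.

Part (a) follows from (14) and (15). For (c), let $\tilde\lambda$ be the image of $\lambda$ under the permutation that exchanges $x$ with $x'$ and $y$ with $y'$. Then $\Theta(x',y')$ computed for $\lambda$ equals $\Theta(x,y)$ computed for $\tilde\lambda$. The marginals of $\lambda$ and $\tilde\lambda$ on $\Lambda\cup\{y\}$ are within Hellinger distance $s'$. Now apply (14), (15) and the Schwarz inequality.

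*Proof of* (b). Fix $\zeta$ and normalize $\alpha(\zeta)$ to be a unit vector, so that $q=r^2$. Put $\delta=|\alpha_{10}-\alpha_{01}|$, and note that $\delta\le\sqrt2\,\Delta(\alpha)$.

Suppose $r\le r_1$. The conditional contribution to $J_{\rm out}-\Theta$ is

$$-(\alpha_{10}^2-v^2)\psi(q)\le2\delta r|\psi(q)|.$$

The conditional contribution to $J_{\rm in}+\Theta$ is

$$(\alpha_{01}^2-v^2)\psi(q)\le(2\delta r+\delta^2)\psi(q)^+.$$

Here $\psi(q)^+\le C$. So by (13), both contributions are at most $C\delta\Delta(\alpha)$. Undo the normalization and sum over $\zeta$, using $\sum_\zeta(\alpha_{10}-\alpha_{01})^2=s^2/2$ and (15). This gives the first term in (b).

Suppose $r>r_1$. Then $\psi(q)>0$ and $\alpha_{01}^2\psi(q)\le(1-q)\psi(q)\le C'$. So both contributions are at most $C'$, which gives the second term. □

PROPOSITION 1. *For $R$ large, $k\in[k_-,k_+]$, $\lambda\le\nu_k$ and $0\le t\le4R^2$,*

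$$\mathcal H_R(\lambda S_R(t),k(t))+c\int_0^t\mathcal D_R(\lambda S_R(s))\,ds\le e^{Ct/R^2}\big(\mathcal H_R(\lambda,k)+R^{-d-1}\big).$$

PROOF. By continuity, we may mix $\lambda$ with a small multiple of $\nu_k$. All marginals are then positive at all times. For $R$ large, $k(s)\ge k_-/2$ by (8).

Fix a time, and write $\lambda$, $k$, $\mathcal H$, $\mathcal D$ for the quantities at that time. We still have $\lambda\le\nu_k$. Deaths act independently at each site, and they act on $\lambda$ and $\nu_k$ in the same way. So they cannot increase $H_n$, and the derivative of $H_n$ is bounded by (10) with $p'=p_R$. In view of (11), it remains to estimate the boundary sum.

For given $n$, define an antisymmetric function $J_n$ on pairs of sites by

$$J_n(x,y)=-J_n(y,x)=\Theta(x,y)\qquad\text{for }x\in B_n,\ y\notin B_n,$$

with $J_n=0$ on all other pairs. Let $J_n(x+\gamma_z)$ be the sum of $J_n$ over the oriented steps of the path. The boundary sum in (10) is the sum of three terms:

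(i) the error made in replacing $J_{\rm out}$ by $\Theta$ and $J_{\rm in}$ by $-\Theta$;

(ii) $\sum_{x,z}p_R(z)[J_n(x,x+z)-J_n(x+\gamma_z)]$;

(iii) $\sum_{x,z}p_R(z)J_n(x+\gamma_z)$.

A pair $(x,z)$ contributes to (i) or (ii) only if $x+\gamma_z$ meets both $B_n$ and its complement. This happens for at most $|z|$ values of $n$. For these values, $c_n\le C\chi_R(x)/R$ and $n\le|x|+R$, so (5) applies. Write $V=V(x,z)$.

*Term* (i). Suppose one of $x,x+z$, call it $x'$, lies in $B_n$, and the other, $y$, does not. We must estimate the probability in Lemma 5(b). Let $\delta=k(1-k)/3$, and let $\bar q=E[u(y^*)\mid\eta|_{B_n\setminus\{x'\}}]$. If $q>k(2-k)$, then either $q-\bar q>\delta$ or $\bar q>k+2\delta$.

For $y'\in Q(y^*)$, we have $s_{x'y'}\le2s_{x'y}+s_{yy'}$ on the set $B_n\cup\{y,y'\}$. So by (5) and (6), the first event has probability at most $C'(V^2+W(y))$.

The second event has probability at most $\delta^{-1}E(u(y^*)-k-\delta)^+$. Since $\lambda\le\nu_k$, this is at most $C'e^{-c'\ell}$ by Hoeffding's inequality.

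The pair $(x,z)$ therefore contributes at most $p_R(z)$ times

$$CV\sqrt{g(y)}+C'(V^2+W(y)+e^{-c'\ell}).$$

*Term* (ii). The coordinates are monotone along $x+\gamma_z$, so the part of the path inside $B_n$ is a single segment. Consequently, the bracket in (ii) either vanishes or has the form $\pm[\Theta(x_1,y_1)-\Theta(x_2,y_2)]$. Here all four sites lie on the path, and $\{x_1,y_1\}$ is a bond of the path, so that $|y_1|=n+1$.

By Lemma 5(c), the bracket is at most $CV(\sqrt{g(y_1)}+V)$. Different values of $n$ give different sites $y_1$.

We now sum (i) and (ii) with weights $c_n/Z_R$. Put

$$U(x,z)=|z|\big(\sqrt{g(x)}+\sqrt{g(x+z)}\big)+\sum_{y\in x+\gamma_z}\sqrt{g(y)},$$

and note that $\langle U(\cdot,z)^2\rangle\le C|z|^2\mathcal H$. The weighted sum is at most

$$\frac1R\sum_zp_R(z)\Big\langle CUV+C'|z|\big(V^2+W(x)+W(x+z)+e^{-c'\ell}\big)\Big\rangle .$$

By (1), (5) and (7), this is at most

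$$\frac CR\sqrt{\mathcal H\mathcal D}+\frac{C'}R\Big(\sum_z|z|^3p_R(z)+\ell^2\Big)\mathcal D+\frac{C'}Re^{-c'\ell}.\tag{16}$$

*Term* (iii). The net number of steps of $\gamma_z$ in direction $e_i$ is $z_i$. By antisymmetry, (iii) equals

$$\sum_i(m_R)_i\sum_xJ_n(x,x+e_i).$$

Each bond crosses the boundary of at most one $B_n$. So by Lemma 5(a) and (8), the weighted sum over $n$ is at most

$$C|m_R|R^{-1}(\mathcal H+\mathcal D)\le CR^{-2}(\mathcal H+\mathcal D).$$

The coefficient of $\mathcal D$ in the middle term of (16) tends to $0$ by (8). Combining these estimates with (11), we find that for $R$ large

$$\frac{d\mathcal H}{dt}\le-c\mathcal D+\frac C{R^2}(\mathcal H+R^{-d-1}).$$

This holds in integrated form. Indeed, our bounds on the derivative of $H_n$ grow only polynomially in $n$, so they may be integrated in time and then summed. Gronwall's inequality completes the proof. □

**4. From small entropy to stochastic domination.** Here we pass from a large scale down to the lattice scale. At each step we run the process, truncate at a slightly lower density, and halve $R$. The entropy decreases geometrically, and the losses in density and in probability are summable.

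PROPOSITION 2. *Let $(\mu_t)$ be an entrance law, and let $0<\varepsilon<k\le k_+$. Suppose that for arbitrarily large $R$ there are $t\in[-3R^2,-2R^2]$ and $\lambda\le\nu_k$ such that*

$$\mathcal H_R(\lambda,k)\le\omega,\qquad\pi(\lambda,\mu_t)\ge\beta .$$

*Then $\pi(\nu_{k-\varepsilon},\mu_T)\ge\beta-Ck\omega/\varepsilon^2$ for every real $T$.*

PROOF. Fix $T$, and take $k_-=k-\varepsilon$. Fix a large power of two $R_*$, and choose $R\ge R_*$ as in the hypothesis with $R^2\ge|T|$. Put

$$R_j=2^{-j}R,\qquad\varepsilon_j=2^{-j-2}\varepsilon+R_j^{-1/4}.$$

For as long as $R_j\ge R_*$, we will construct densities $k_j\in[k-\varepsilon,k]$, measures $\lambda_j\le\nu_{k_j}$ and times $t_j\in[T-4R_j^2,T-R_j^2]$. We start from the given $k$, $\lambda$ and $t$. Write $\omega_j=\mathcal H_{R_j}(\lambda_j,k_j)$.

*Running the process.* By Proposition 1, there is a $t_{j+1}\in[T-R_j^2,T-R_j^2/4]$ with the following property. If $s=t_{j+1}-t_j$, $\tilde\lambda=\lambda_jS_{R_j}(s)$ and $\tilde k=k_je^{-\kappa_{R_j}s}$, then

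$$\mathcal H_{R_j}(\tilde\lambda,\tilde k)+R_j^2\mathcal D_{R_j}(\tilde\lambda)\le C(\omega_j+R_j^{-d-1}).\tag{17}$$

By (9), $\pi(\tilde\lambda,\mu_{t_{j+1}})\ge\pi(\lambda_j,\mu_{t_j})$.

Set $k_{j+1}=\tilde k-\varepsilon_j$. The total decrease in density over all steps, including a final run of the process below, is at most

$$\frac\varepsilon2+\sum_{R_j\ge R_*}\big(R_j^{-1/4}+4R_j^2\kappa_{R_j}\big).$$

By (8), this is less than $\varepsilon$ when $R_*$ is large.

*Truncating.* Let $K$ be a large integer, and let $\theta$ be a small negative power of 2. Use blocks of side $\ell=\theta R_j$, and define

$$M=\max_{|x|\le KR_j}(\tilde k-u(x^*))^+.$$

Apply Lemma 3 to $\tilde\lambda$ at density $k_{j+1}$. For $|x|\le KR_j$, take $G_x=\{E[M\mid\mathcal F_x]\le\varepsilon_j\}$. For other $x$, take $G_x$ to be the whole space. Let $\lambda_{j+1}$ be the resulting measure.

If $|x|\le KR_j$, then $\bar q_x\ge k_{j+1}$ on $G_x$. So on $G_x$, (3) gives

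$$h_{k_{j+1}}(q_x\wedge k_{j+1})\le C(\sqrt{q_x}-\sqrt{\bar q_x})^2.$$

If $|x|>KR_j$, we use instead

$$h_{k_{j+1}}(q_x\wedge k_{j+1})\le h_{\tilde k}(q_x),\qquad\chi_{R_{j+1}}(x)\le e^{-K}\chi_{R_j}(x).$$

Together with (7), these bounds give

$$\omega_{j+1}\le C\theta^2R_j^2\mathcal D_{R_j}(\tilde\lambda)+Ce^{-K}\mathcal H_{R_j}(\tilde\lambda,\tilde k),$$

where $C$ does not depend on $K$ or $\theta$. By (17), we can fix $K$ and $\theta$, depending only on $p(\cdot)$ and $k_+$, so that $\omega_{j+1}\le\frac18(\omega_j+R_j^{-d-1})$. By induction,

$$\omega_j\le8^{-j}\omega+R_j^{-d-1}.\tag{18}$$

*The loss in probability.* Under $\nu_{\tilde k}$, the Chernoff bound gives

$$P(\tilde k-u(x)\ge r)\le\exp(-\ell^dr^2/(2\tilde k)),\qquad r\ge0.$$

Hence the $\nu_{\tilde k}$-expectation of $\exp(\ell^dM^2/(4\tilde k))$ is at most $2|B_{KR_j}|$. The variable $M$ depends only on the sites in $B_{(K+1)R_j}$. The entropy inequality, (4) and (17) then show that under $\tilde\lambda$,

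$$EM^2\le\frac{4\tilde k}{\ell^d}\big(H_{(K+1)R_j}+\log(2|B_{KR_j}|)\big)\le Ck(\omega_j+R_j^{-d}\log R_j).$$

By Doob's inequality, $\tilde\lambda(\bigcap_xG_x)\ge1-EM^2/\varepsilon_j^2$. Using (2) and (18), the total decrease of $\pi(\lambda_j,\mu_{t_j})$ over all steps is at most

$$Ck\sum_{R_j\ge R_*}\Big(\frac{8^{-j}4^{j}\omega}{\varepsilon^2}+R_j^{1/2-d}\log R_j\Big)\le\frac{Ck\omega}{\varepsilon^2}+CR_*^{-1/4}.$$

*Conclusion.* When $R_j=R_*$, run $\lambda_j$ with $S_{R_*}$ from time $t_j$ to time $T$. This produces a measure $\lambda_*$ and a density $k_*\in[k-\varepsilon,k]$ with

$$\pi(\lambda_*,\mu_T)\ge\beta-Ck\omega/\varepsilon^2-CR_*^{-1/4}.$$

By Proposition 1, (4) and (18), the entropy of $\lambda_*$ relative to $\nu_{k_*}$ on $B_{R_*}$ is at most $C(R_*^d8^{-j}\omega+R_*^{-1})$.

Let $R\to\infty$, so that $j\to\infty$, and then let $R_*\to\infty$. By Pinsker's inequality, a subsequence of the measures $\lambda_*$ converges weakly to some $\nu_\rho$ with $\rho\ge k-\varepsilon$. The result follows from the upper semicontinuity of $\pi$. □

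The entrance laws form a convex set. By the Feller property, this set is compact in the topology of weak convergence at each time. For its extreme points, we have the following zero–one law.

LEMMA 6. *Let $(\mu_t)$ be an extremal entrance law, and let $0<\rho<1$. If $\inf_T\pi(\nu_\rho,\mu_T)>0$, then $\nu_\rho\le\mu_T$ for all $T$.*

PROOF. Choose $\beta\in(0,1)$ smaller than the infimum. Condition an optimal coupling of $\nu_\rho$ and $\mu_{-n}$ on the event $\{\xi\le\eta\}$, and evolve its two marginals from time $-n$. Let $n\to\infty$ along a subsequence. This gives entrance laws $(\lambda_t)$ and $(\mu_t')$ such that $\lambda_t\le\mu'_t$ and, for all events $G$,

$$\beta\lambda_t(G)\le\nu_\rho(G),\qquad\beta\mu_t'(G)\le\mu_t(G).$$

Since $(\mu_t-\beta\mu'_t)/(1-\beta)$ is an entrance law, extremality gives $\mu'_t=\mu_t$.

The first inequality gives $\mathcal H_R(\lambda_t,\rho)\le Z_R^{-1}\log(1/\beta)\to0$. By Lemma 3, the truncation of $\lambda_t$ at $\rho$ satisfies the same bound, and it lies below $\lambda_t$. So Proposition 2 applies to $(\lambda_t)$, with probability 1 in place of $\beta$ and with $\omega$ arbitrarily small. Hence $\nu_{\rho-\varepsilon}\le\lambda_T\le\mu_T$ for every $\varepsilon\in(0,\rho)$. Now let $\varepsilon\to0$. □

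**5. A gradient estimate near the lowest density.** Given an entrance law, set

$$\bar\mu_R=R^{-2}\int_{-3R^2}^{-2R^2}\mu_t\,dt .$$

By (12) and convexity, $\mathcal D_R(\bar\mu_R)\le C/R$. The point of the next estimate is that its right side is proportional to $(k-a)^2$, with a constant that stays bounded as $k$ decreases to $a$. This is so even if $a=0$.

PROPOSITION 3. *Suppose that $\nu_a\le\mu_t$ for all $t$, and that $0\le a<k\le k_+$. Then, for $0<\theta\le1$,*

$$\limsup_{R\to\infty}\ \max_{|z|\le\theta R}\big\langle E^{\bar\mu_R}\big(u(x)\wedge k-u(x+z)\wedge k\big)^2\big\rangle\le C\theta^2(k-a)^2 .$$

PROOF. Write $\bar\mu=\bar\mu_R$, and let $\Phi(\mu)=\langle E^\mu h_k(u(x)\wedge k)\rangle$. This is the integral of a decreasing function of $\eta$. So for all $t$,

$$0\le\Phi(\mu_t)\le\Phi(\nu_a)=h_k(a)+o(1).$$

Fix $\tau\in(0,1)$. The error terms below are uniform in $0\le s\le\tau R^2$. The measure $\bar\mu S(s)$ is the average of $\mu_t$ over the same time interval as $\bar\mu$, shifted by $s$. It is therefore within $\tau$ of $\bar\mu$ in total variation, and

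$$\Phi(\bar\mu S(s))\ge\Phi(\bar\mu)-\tau h_k(a)-o(1).\tag{19}$$

Let $\lambda$ be the truncation of $\bar\mu$ at $k$. By Lemmas 3 and 1(b),

$$\mathcal H_R(\lambda,k)\le\Phi(\bar\mu)+o(1).\tag{20}$$

By (9), we can couple $\xi\sim\lambda S_R(s)$ and $\eta\sim\bar\mu S(s)$ so that $\xi\le\eta$. Denote their block averages by $u^\xi\le u^\eta$, and put

$$\Gamma_s=\langle E(u^\xi(x)-u^\eta(x)\wedge k)^2\rangle .$$

For $0\le v\le w\le1$, we have

$$h_k(v)\ge h_k(w\wedge k)+2(v-w\wedge k)^2.$$

This holds because $h_k''\ge4$ and $h_k'(w\wedge k)(v-w\wedge k)\ge0$. Since $k(s)=k-o(1)$, Lemma 1(a) now gives

$$\mathcal H_R(\lambda S_R(s),k(s))\ge\langle Eh_k(u^\xi(x))\rangle-o(1)\ge\Phi(\bar\mu S(s))+2\Gamma_s-o(1).\tag{21}$$

Insert (20) and (21) into Proposition 1, and use (19). The leading terms $\Phi(\bar\mu)$ cancel, leaving

$$2\Gamma_s+c\int_0^s\mathcal D_R(\lambda S_R(s'))\,ds'\le C\tau h_k(a)+o(1).$$

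So there is an $s\le\tau R^2$ at which

$$R^2\mathcal D_R(\lambda S_R(s))\le Ch_k(a)+o(1),\qquad\Gamma_s\le C\tau+o(1).$$

By (3), $kh_k(a)\le C(k-a)^2$. Lemma 2 therefore shows that, for $|z|\le\theta R$,

$$\langle E(u^\xi(x)-u^\xi(x+z))^2\rangle\le C\theta^2(k-a)^2+o(1).$$

Replace $u^\xi$ by $u^\eta\wedge k$, and then replace $\bar\mu S(s)$ by $\bar\mu$. This changes $C$ and adds at most $C\tau+o(1)$ to the right side. Let $R\to\infty$ and then $\tau\to0$. □

**6. Stationary measures and convergence.** We can now prove the main result.

THEOREM 1. *Suppose that $d\ge1$, and that $p(\cdot)$ is irreducible and satisfies* (1). *Then, for every entrance law $(\mu_t)$ of the exclusion process, there is a probability measure $\sigma$ on $[0,1]$ such that*

$$\mu_t=\int_{[0,1]}\nu_\rho\,\sigma(d\rho)\qquad\text{for all }t.$$

PROOF. The entrance laws of this form make up a closed convex set. By the Krein–Milman theorem, we may therefore assume that $(\mu_t)$ is extremal. Let $a$ be the largest number such that $\nu_a\le\mu_t$ for all $t$. Let $b$ be the smallest number such that $\mu_t\le\nu_b$ for all $t$. We will show that

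$$\lim_{R\to\infty}\langle E^{\bar\mu_R}\eta(x)\rangle=a.\tag{22}$$

The holes form an exclusion process with step distribution $p(-\cdot)$, which satisfies the same hypotheses. Applying (22) to the holes shows that the limit also equals $b$. So $a=b$ and $\mu_t=\nu_a$, as required.

The average in (22) is at least $a$. Suppose that, for some $\beta>0$, it is at least $a+4\beta$ along a sequence of scales. We restrict $R$ to this sequence, and set

$$k_j=a+2^{-j}\beta,\qquad k_+=k_0<1.$$

For $R$ large, $E^{\bar\mu_R}\langle u\rangle\ge a+3\beta$. Since $u\le k_0+1\{u>k_0\}$, it follows that

$$\bar\mu_R\big\{\langle1\{u(x)>k_0\}\rangle\ge\beta\big\}\ge\beta.\tag{23}$$

Let $\delta>0$ be small. It will be chosen at the end, depending only on $p(\cdot)$, $a$ and $\beta$.

*Finding a density that is rarely undershot.* Let $K\ge1$ and $N\ge2K$ be integers. The intervals $(k_{j+1},k_j]$ are disjoint. So there is a $j<N^2$ such that, along a subsequence,

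$$\langle\bar\mu_R\{k_{j+1}<u(x)\le k_j\}\rangle\le N^{-2}.$$

Put $k=k_{j+1}$ and $Y(x)=1\{u(x)\le k\}$. If $Y(x)\ne Y(x+z)$, then one of two things happens. Either one of $u(x),u(x+z)$ lies in $(k_{j+1},k_j]$, or

$$|u(x)\wedge k_j-u(x+z)\wedge k_j|\ge(k_j-a)/2.$$

By Proposition 3 at density $k_j$ and Chebyshev's inequality, for $|z|\le\theta R$ and $\theta\le1$,

$$\langle\bar\mu_R\{Y(x)\ne Y(x+z)\}\rangle\le CN^{-2}+C\theta^2+o(1).$$

For $R\ge N$, any $z\in B_{KR}$ is a sum of $N$ vectors of norm at most $2KR/N$, with all partial sums in $B_{KR}$. Summing the last estimate over these $N$ steps gives

$$\max_{|z|\le KR}\langle\bar\mu_R\{Y(x)\ne Y(x+z)\}\rangle\le CK^2e^K/N+o(1).$$

The pairs $x,y$ with $|x-y|>KR$ have total weight at most $Ce^{-K/4}$. Hence

$$2E^{\bar\mu_R}[\langle Y\rangle(1-\langle Y\rangle)]=\sum_{x,y}\frac{\chi_R(x)\chi_R(y)}{Z_R^2}\bar\mu_R\{Y(x)\ne Y(y)\}\le Ce^{-K/4}+\frac{CK^{d+2}e^K}N+o(1).$$

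Choose $K$, and then $N$, so that $E^{\bar\mu_R}[\langle Y\rangle(1-\langle Y\rangle)]\le\delta\beta^2/2$ for $R$ large. On the event in (23), we have $1-\langle Y\rangle\ge\beta$. So by Markov's inequality,

$$\bar\mu_R\{\langle Y\rangle\le\delta\}\ge\beta/2 .$$

*Constructing a measure with small entropy.* The times $t\in[-3R^2,-2R^2]$ with $\mu_t\{\langle Y\rangle\le\delta\}\ge\beta/4$ make up a fraction at least $\beta/4$ of that interval. By (12), one of them also satisfies $\mathcal D_R(\mu_t)\le C/(\beta R)$. Fix such a $t$, and compute the $q_x$ under $\mu_t$. We have

$$h_k(u(x)\wedge k)\le h_k(a)Y(x)+[h_k(u(x)\wedge a)-h_k(a)].$$

The term in brackets is nonnegative, and it has expectation $o(1)$ because $\nu_a\le\mu_t$. So by Lemma 1(b), for $R$ large,

$$\mu_t\{\langle h_k(q_x\wedge k)\rangle\le2\delta h_k(a)\}\ge\beta/5 .$$

Apply Lemma 3 to $\mu_t$ with the events

$$G_x=\Big\{Z_R^{-1}\sum_{y\preceq x}\chi_R(y)h_k(q_y\wedge k)\le2\delta h_k(a)\Big\}\in\mathcal F_x .$$

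This produces a measure $\lambda\le\nu_k$ with

$$\mathcal H_R(\lambda,k)\le2\delta h_k(a),\qquad\pi(\lambda,\mu_t)\ge\beta/5 .$$

*The contradiction.* Apply Proposition 2 with $\varepsilon=(k-a)/2$ and $\omega=2\delta h_k(a)$. By (3), $k\omega/\varepsilon^2\le C\delta$. So

$$\pi(\nu_{(a+k)/2},\mu_T)\ge\beta/5-C\delta\qquad\text{for all }T.$$

The constant $C$ depends only on $p(\cdot)$ and $k_+=a+\beta$. We may therefore choose $\delta$ at the outset so that the right side is positive. Lemma 6 then gives $\nu_{(a+k)/2}\le\mu_T$ for all $T$. Since $k>a$, this contradicts the definition of $a$, and (22) is proved. □

COROLLARY 1. *Under the hypotheses of Theorem 1, the extremal stationary measures are exactly $\{\nu_\rho,\ 0\le\rho\le1\}$.*

PROOF. A stationary measure is a constant entrance law. So the stationary measures are exactly the exchangeable ones, and de Finetti's theorem identifies their extreme points. □

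COROLLARY 2. *Under the hypotheses of Theorem 1, let $\mathcal U$ be a weakly open set of probability measures that contains all exchangeable measures. Then there is a $t_0$ such that $\mu S(t)\in\mathcal U$ for every $t\ge t_0$ and every initial measure $\mu$.*

PROOF. Otherwise, there are measures $\mu^n$ and times $t_n\to\infty$ with $\mu^nS(t_n)\notin\mathcal U$. Pass to a subsequence along which $\mu^nS(t_n+t)$ converges for every integer $t$. By the Feller property, the limits extend to an entrance law $(\mu_t)$. It has $\mu_0\notin\mathcal U$, which contradicts Theorem 1. □

**7. Open problems.** The following questions are not answered here.

1. Does Corollary 1 hold for $d\ge2$ when $p(\cdot)$ has mean zero and only a first moment? This is what remains of problem #5 in Chapter VIII of [10]. We used the second moment in (8) and (16). Without it, $Rm_R$ can be unbounded, so the drift of the truncated kernel need not be negligible on the diffusive scale.

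2. Corollary 2 does not identify the limit. For which $\mu$ does $\mu S(t)$ converge to a given $\nu_\rho$? For symmetric $p(\cdot)$, the answer is in Section 1 of Chapter VIII of [10].

3. Does every irreducible finite range $p(\cdot)$ with nonzero mean have a nonexchangeable stationary measure when $d\ge2$? A positive answer to problem 3 or problem 5 of [2] would imply this. Together with Corollary 1, it would show that, for finite range, mean zero is exactly the condition for all stationary measures to be exchangeable.
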